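\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\def\bx{\mathbf x}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bP{\mathbb P}
\def\bE{\mathbb E}
\def\Lcal{\mathcal L}
\def\T{{\sf T}}
\newcommand{\wn}[1]{\|#1\|_{\mathrm w}}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator*{\argmin}{argmin}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newenvironment{prooftitle}[1]{\par\medskip\noindent\textsc{Proof #1}\par\noindent}{\hfill$\Box$\par\medskip}

\begin{document}

\title{Independent component analysis under non-Gaussianity alone: minimax rates and computational limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Independent Component Analysis (ICA), non-Gaussianity of the sources is enough to identify the unmixing matrix. We ask whether it is also enough to estimate it. Statistically, it is. With $d$ sources at Kolmogorov distance at least $\kappa$ from the Gaussian family, $n$ observations and contamination level $\eta$, the minimax error is of order $\min\{1,(\sqrt{d/n}+\eta)/\kappa\}$. The rate is attained by an estimator with no tuning parameters, without any moment, density or shape assumption, and the direction of a source with an atom is recovered exactly. The proof rests on a sharp, dimension-free stability version of the Darmois--Skitovich theorem. Computationally, it is not enough. If learning with errors is hard, then for every small $a>0$ there are identifiable ICA models with known, strongly log-concave sources that can be unmixed from $d^{1+a}$ observations, but in which no polynomial-time algorithm finds a direction with non-vanishing correlation with any source. In particular, the log-concave maximum likelihood estimator for ICA cannot be computed, even approximately, in polynomial time.
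\end{abstract}

\section{Introduction}

Independent Component Analysis (ICA) is a standard tool for separating signals in engineering, neuroimaging and econometrics. It represents an observed vector in $\bR^d$ as
\[
X=AS,
\]
where the mixing matrix $A$ is invertible and the sources $S_1,\ldots,S_d$ are independent. The subject rests on the theorem of \citet{Darmois} and \citet{Skitovich}. This implies that the unmixing matrix $W=A^{-1}$ is determined, up to the order and scale of its rows, provided that no source is constant and at most one is Gaussian \citep{Comon,EK}. Identification therefore needs no moments, densities or smoothness. One would like to know whether the same is true of estimation, and what it costs in observations and in computation.

The available guarantees ask for more than identification does. For fixed $d$, root-$n$ rates have been obtained under moment or smoothness conditions \citep{ST,CB05,CB06}. \citet{SY} argued that smoothness assumptions and tuning parameters can both be dispensed with, and proved that maximum likelihood over log-concave marginals is consistent whenever the model is identifiable and the sources have finite means. They gave no rate, and their algorithm is not guaranteed to find the maximum. For growing $d$, \citet{AY} established the minimax rate $\sqrt{d/n}$ when every source has more than eight moments and excess kurtosis bounded away from zero. They also showed that low-degree polynomial algorithms then need about $d^2$ observations, and that this many suffice in polynomial time. Other polynomial-time methods are analysed through cumulants \citep{GVX}, including those for heavy tails \citep{AGNR} and for contaminated data \citep{KS}, or treat a specific source distribution \citep{JKV}. \citet{KCR} estimate log-concave ICA densities efficiently under an eigenvalue gap or a kurtosis condition, and \citet{SMF} study how identifiability deteriorates for nearly Gaussian sources.

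In this paper, we answer the question in both its statistical and its computational form. Let $\kappa_j$ be the Kolmogorov distance from $S_j$ to the Gaussian family. We define an affine equivariant estimator, with nothing to tune, that recovers the $j$th row of $W$ from $n$ observations with error of order
\[
\frac{1}{\kappa_j}\biggl(\sqrt{\frac dn}+\eta\biggr),
\]
simultaneously for all $j$, where $\eta$ is the level of contamination. Apart from a convention that fixes their scales, the sources are arbitrary. The rate is optimal in all four of $n$, $d$, $\eta$ and $\kappa_j$, even if the sources are known and log-concave. We then show that, under a standard cryptographic hypothesis, no polynomial-time procedure has any comparable guarantee. Thus the gap between $d$ and $d^2$ observations that exists under a kurtosis condition becomes super-polynomial without one, and log-concavity does not close it.

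The key to the upper bound is a quantitative Darmois--Skitovich theorem. Section~\ref{Sec:Notation} introduces the measure of dependence in which it is stated. Section~\ref{Sec:Two} gives the sharp inequality for two sources, and Section~\ref{Sec:General} extends it to any number of sources with no loss in the dimension. Our estimator is studied in Section~\ref{Sec:Est}, where we also give the matching lower bound and the hardness results. All proofs are in Section~\ref{Sec:Proofs}.

\section{Approximately independent linear forms}

Our estimator makes the coordinates of $WX$ as nearly independent as the data allow. We therefore begin by asking what approximate independence implies at the population level.

\subsection{Notation and overview}
\label{Sec:Notation}

Throughout, $d\geq2$, and $C,c_0,c_1,\ldots$ denote positive universal constants; the value of $C$ may change from line to line. We write $\|\cdot\|$ for the Euclidean norm, $e_1,\ldots,e_d$ for the standard basis, $\Lcal(Y)$ for the law of $Y$, and $\gamma$, $\phi$, $\Phi$ for the standard Gaussian law, density and distribution function. Point masses count as Gaussian. With $d_{\mathrm K}$ denoting the supremum distance between distribution functions, the \emph{non-Gaussianity} and the \emph{concentration function} of a real random variable $Y$ are
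\[
\kappa(Y)=\inf_{\nu\text{ Gaussian}}d_{\mathrm K}\bigl(\Lcal(Y),\nu\bigr),\qquad Q(Y;t)=\sup_{y\in\bR}\bP(y\leq Y\leq y+t).
\]
The Gaussian family is weakly closed, so $\kappa(Y)>0$ whenever $Y$ is not Gaussian. Adding an independent variable to $Y$ cannot increase $Q(Y;t)$.

A \emph{wedge} in $\bR^k$ is an intersection of two sets, each of the form $\{x:u^\T x\leq t\}$ or $\{x:u^\T x<t\}$, where $u=0$ is allowed. For a finite signed measure $\mu$, let
\[
\wn{\mu}=\sup\{|\mu(B)|:B\text{ is a wedge}\}.
\]
On the line the wedges are the intervals, so $d_{\mathrm K}(\mu,\nu)\leq\wn{\mu-\nu}\leq2d_{\mathrm K}(\mu,\nu)$ for probability measures. Affine preimages and sections of wedges are again wedges. Hence the norm does not increase under affine maps, and
\begin{equation}
\label{Eq:Product}
\wn{\mu\otimes\nu}\leq\wn{\mu}\|\nu\|_1,\qquad \wn{\mu*\nu}\leq\wn{\mu}\|\nu\|_1,
\end{equation}
where $\|\nu\|_1$ is the total mass of $|\nu|$. For random vectors $U$ and $V$, put
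\[
\dep(U,V)=\wn{\Lcal(U,V)-\Lcal(U)\otimes\Lcal(V)}.
\]
This does not increase when affine maps are applied to $U$ and $V$ separately. Finally, for $X\sim P$ on $\bR^d$ and an invertible matrix $W$, define
\[
D(W;P)=\max_J\dep\bigl((WX)_J,(WX)_{J^c}\bigr),
\]
where $J$ ranges over the non-empty proper subsets of $\{1,\ldots,d\}$. Then $D(W;P)=0$ if and only if $WX$ has independent components, and $D$ is unchanged when the rows of $W$ are permuted or rescaled. Only two blocks are compared at a time, so by~\eqref{Eq:Product},
\begin{equation}
\label{Eq:Lip}
|D(W;P)-D(W;\tilde P)|\leq3\wn{P-\tilde P}
\end{equation}
in every dimension.

\subsection{Rotations of two sources}
\label{Sec:Two}

Our first result says that rotating two independent variables creates dependence at least in proportion to the angle multiplied by their non-Gaussianity.

\begin{thm}
\label{Thm:Two}
There is a universal constant $C_1$ such that, for all independent real random variables $S$ and $Z$ and all $\theta\in\bR$,
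\[
|\sin2\theta|\,\kappa(S)\leq C_1\dep(S\cos\theta+Z\sin\theta,\,-S\sin\theta+Z\cos\theta).
\]
\end{thm}

Both factors on the left are of the right order, as~\eqref{Eq:KL} below and Pinsker's inequality show. The constant comes from a compactness argument and is not explicit.

The stability of this characterisation of the Gaussian law is an old topic, surveyed by \citet{Lukacs} and \citet{MK}. The bounds in terms of distribution functions described there, such as that of \citet{Gabovich}, are logarithmic or slower and need moment or tightness conditions. They measure dependence on quadrants only, so their hypothesis is weaker than ours. In the uniform metric on characteristic functions, a linear bound at $\theta=\pi/4$ is due to Klebanov and Yanushkevichius, and was extended to vectors by \citet{MK}. Empirical distributions do not in general converge in that metric. For statistical purposes we need a metric in which they do, and we need the behaviour as $\theta\to0$.

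\subsection{General linear transformations}
\label{Sec:General}

Now let $S=(S_1,\ldots,S_d)^\T$ have independent components, and write $\kappa_j=\kappa(S_j)$. Let $G$ be any invertible matrix, with rows $g_1^\T,\ldots,g_d^\T$, and set $\delta=D(G;\Lcal(S))$.

\begin{thm}
\label{Thm:General}
There is a universal constant $c_0>0$ with the following property. If $\kappa_j>0$ and $\delta\leq c_0\kappa_j$, then there is a row $i=i(j)$ with $G_{ij}\neq0$ such that, for all $t\geq0$ and all positive integers $m$ with $m\delta\leq c_0\kappa_j$,
\begin{align}
Q\biggl(\sum_{k\neq j}\frac{G_{ik}}{G_{ij}}S_k;\frac{2t}{m}\biggr)&\geq Q(S_j;t)-4m\delta,\label{Eq:Row}\\
Q\Bigl(G_{lj}S_j;\frac{2t}{m}\Bigr)&\geq Q\biggl(\sum_{k\neq j}G_{lk}S_k;t\biggr)-4m\delta\qquad\text{for every }l\neq i.\label{Eq:Col}
\end{align}
\end{thm}

Take $m$ to be a small multiple of $\kappa_j/\delta$. Then~\eqref{Eq:Row} says that one coordinate of $GS$ is proportional to $S_j$ plus interference whose spread is smaller by a factor of order $\delta/\kappa_j$. Likewise,~\eqref{Eq:Col} says that $S_j$ leaks into each other coordinate by a factor of the same order at most. Nothing is assumed about the other sources, any number of which may be Gaussian.

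To express this in terms of the entries of $G$, we use the losses
\[
r_j(G)=\min_i\sin\angle(g_i,e_j),\qquad r(G)=\max_jr_j(G),
\]
where angles are between lines. Once $r(G)<1/\sqrt2$, the minimising rows for different $j$ are distinct, so $G$ is close to a scaled permutation matrix. Such losses are meaningful only after the scales of the sources have been fixed. In place of unit variances we require, for some $\beta\in(0,1/4]$ and $L\geq1$, that
\begin{equation}
\label{Eq:Scale}
Q(S_k;1/L)\leq1-2\beta\quad\text{and}\quad Q(S_k;L)\geq1-\beta,\qquad k=1,\ldots,d.
\end{equation}
Any finite collection of non-constant sources satisfies~\eqref{Eq:Scale}: choose $\beta$ small and then $L$ large.

\begin{corollary}
\label{Cor:Loss}
Assume~\eqref{Eq:Scale}.
\begin{enumerate}
\item If $\kappa_j>0$, then $r_j(G)\leq CL^2\beta^{-3/2}\delta/\kappa_j$.
\item If $S_j$ has an atom, then there is $\delta_j>0$, depending only on $\Lcal(S_j)$ and $\beta$, such that $r_j(G)=0$ whenever $\delta\leq\delta_j$.
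\item If at most one source is Gaussian, then $r(G)\leq K\delta$, where $K$ depends only on $\Lcal(S)$.
\end{enumerate}
\end{corollary}

\section{Minimum dependence estimation for ICA models}
\label{Sec:Est}

\subsection{Estimating procedure and theoretical properties}

Let $P=\Lcal(AS)$. We call $\bx_1,\ldots,\bx_n$ an \emph{$\eta$-contaminated sample} if they are independent, with a common law at total variation distance at most $\eta$ from $P$. Writing $\hat P^n$ for their empirical distribution, we propose the estimator
\begin{equation}
\label{Eq:Est}
\hat W\in\argmin_{W\text{ invertible}}D(W;\hat P^n).
\end{equation}
The criterion takes values in $\{0,n^{-2},2n^{-2},\ldots,1\}$, so a minimiser always exists. The set of minimisers is affine equivariant, and no pre-whitening is needed. Minimising a measure of dependence is a familiar approach to ICA \citep{BJ,CB05,MT}, and the robustness of minimum distance procedures goes back to \citet{DL}. The contribution here is the modulus of continuity supplied by Theorem~\ref{Thm:General}.

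\begin{thm}
\label{Thm:Upper}
Let $s>0$ and $\epsilon=\sqrt{(d+s)/n}+\eta$. For every invertible $A$ and all source distributions, with probability at least $1-e^{-s}$, every minimiser in~\eqref{Eq:Est} satisfies $D(\hat WA;\Lcal(S))\leq C\epsilon$. Under~\eqref{Eq:Scale}, the following therefore hold.
\begin{enumerate}
\item On the same event, $r_j(\hat WA)\leq CL^2\beta^{-3/2}\epsilon/\kappa_j$ for every $j$ with $\kappa_j>0$.
\item If $S_j$ has an atom, there is $b_j>0$, depending only on $\Lcal(S_j)$ and $\beta$, such that $r_j(\hat WA)=0$ with probability at least $1-e^{-b_jn}$ whenever $\max(d/n,\eta)\leq b_j$.
\item In every fixed identifiable ICA model, $r(\hat WA)=O_p(n^{-1/2})$ when $\eta=0$.
\end{enumerate}
\end{thm}

The data enter the proof only through $\wn{\hat P^n-P}$. The theorem therefore also holds if an adversary inspects a clean sample and replaces $\eta n$ of its points. On the class of sources considered by \citet{AY}, compactness shows that~\eqref{Eq:Scale} holds uniformly and that $\kappa_j$ is bounded below, and for orthogonal $A$ our loss agrees with theirs once it is below $1/\sqrt2$. Part~1 thus recovers their rate with the moment and kurtosis conditions removed.

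\subsection{Minimax optimality}

Both of our lower bounds use sources with density
\begin{equation}
\label{Eq:Ripple}
f_{\rho,\omega}(x)=\frac{\phi(x)(1+\rho\cos\omega x)}{1+\rho e^{-\omega^2/2}}.
\end{equation}

\begin{lemma}
\label{Lem:Ripple}
There is a universal $\omega_0\geq2$ such that, if $\omega\geq\omega_0$, $0<\rho\leq1/(4\omega^2)$ and $Y$ has density $f=f_{\rho,\omega}$, then
\[
\bE Y^2\leq1,\qquad |(\log f)''+1|\leq2\rho\omega^2\leq\tfrac12,\qquad c_1\rho/\omega\leq\kappa(Y)\leq C\rho/\omega.
\]
\end{lemma}

These densities are symmetric, analytic and strongly log-concave. Define the minimax risk
\[
\mathcal R(n,d,\kappa,\eta)=\inf_{\tilde W}\sup\bE\,r(\tilde WA),
\]
where the infimum is over all estimators, and the supremum is over all invertible $A$, all sources that satisfy~\eqref{Eq:Scale} and $\min_j\kappa_j\geq\kappa$, and all $\eta$-contaminated samples.

\begin{thm}
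\label{Thm:Minimax}
There are universal constants $c_2,\kappa_0>0$ such that, if $L\geq2\beta^{-1/2}$, then for all $n\geq1$, $d\geq2$, $\kappa\in(0,\kappa_0]$ and $\eta\in[0,1]$,
\[
c_2\leq\frac{\mathcal R(n,d,\kappa,\eta)}{\min\bigl\{1,(\sqrt{d/n}+\eta)/\kappa\bigr\}}\leq CL^2\beta^{-3/2}.
\]
The lower bound remains valid when $A$ is orthogonal and the sources have a common, known, strongly log-concave density.
\end{thm}

Uniformly consistent unmixing is therefore possible exactly when $n\kappa^2/d\to\infty$ and $\eta/\kappa\to0$. The estimator~\eqref{Eq:Est} achieves it without knowledge of $\kappa$, $\eta$, $\beta$ or $L$.

\subsection{Computational limits}

We do not offer a fast algorithm for~\eqref{Eq:Est}. In this subsection we show that no estimator with its guarantees can have one, assuming the hardness of learning with errors (LWE). Algorithms may be randomised and non-uniform. Real numbers are handled to polynomially many bits and, as is customary, we suppress the exponentially small rounding errors. The \emph{advantage} of a test is the absolute difference between its rejection probabilities under the two hypotheses.

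\medskip
\noindent\textbf{Hypothesis (LWE).} \emph{There are polynomially bounded integers $q=q(k)\geq k^2$ and numbers $0<\sigma=\sigma(k)\leq q/k$ with the following property. Draw $t$ uniformly from $\{-1,1\}^k$. Given $t$, draw polynomially many independent pairs $(u,\,u^\T t+e\bmod q)$, where $u$ is uniform on $\bZ_q^k$ and, independently, $e\in\bZ$ has probabilities proportional to $\exp\{-e^2/(2\sigma^2)\}$. Then every polynomial-time test between these pairs and independent uniform elements of $\bZ_q^k\times\bZ_q$ has advantage tending to zero as $k\to\infty$.}
\medskip

By \citet{Micciancio}, this follows from the usual form of the LWE assumption with polynomial modulus. That in turn follows from the worst-case quantum hardness of approximating short vectors in lattices to within polynomial factors \citep{Regev}.

\begin{thm}
\label{Thm:Hard}
Assume (LWE) and fix $a\in(0,1/4)$. Let $k=\lfloor d^{a/7}\rfloor$ and $f=f_{\rho,\omega}$ with $\omega=k^2$ and $\rho=1/(4k^4)$, so that $f$ has non-Gaussianity at least $d^{-a}$ for large $d$. Let $W$, with rows $w_j^\T$, be a Haar distributed orthogonal matrix. Given $W$, let $\bx_1,\ldots,\bx_n$ be independent with density $\prod_{j=1}^df(w_j^\T x)$, where $n$ is bounded by any fixed polynomial in $d$. Then, as $d\to\infty$:
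\begin{enumerate}
\item every polynomial-time test between this sample and a sample from $N(0,I_d)$ has advantage tending to zero;
\item every unit vector $\hat v$ computed from the sample in polynomial time satisfies
\[
\bP\Bigl(\max_j|w_j^\T\hat v|\geq d^{a-1/2}\Bigr)\to0.
\]
\end{enumerate}
\end{thm}

On the same instances, Theorem~\ref{Thm:Upper} recovers all $d$ directions as soon as $n/d^{1+2a}\to\infty$. An efficient algorithm, by contrast, does scarcely better than a random guess, even with $d^{100}$ observations and knowledge of $f$. This is compatible with \citet{GVX}, because each cumulant of $f$ of fixed order greater than two is super-polynomially small.

The closest earlier results are those of \citet{BRST} and \citet{GVV}, who hide periodic directions in a Gaussian distribution. Their instances retain a Gaussian subspace of growing dimension, and so are not identifiable ICA models. We borrow their rejection sampling and their passage from the torus to Gaussian space. The new difficulty is that all $d$ directions must be hidden together, although any $d-1$ of them determine the last. We overcome it by storing the secret in the signs of blocks of columns of $W$, which preserves orthogonality, and by writing $f$ as a mixture so that only a small random set of sources is non-Gaussian in any one observation.

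Finally, we return to the estimator of \citet{SY}, which maximises
\[
\ell^n(W,f_1,\ldots,f_d)=\log|\det W|+\frac1n\sum_{i=1}^n\sum_{j=1}^d\log f_j(w_j^\T\bx_i)
\]
over invertible matrices and upper semi-continuous log-concave densities. Call $(\tilde W,\tilde f_1,\ldots,\tilde f_d)$ a \emph{candidate} if it is feasible and each $\log\tilde f_j$ is piecewise linear on its support, specified by its knots and its values there. The maximiser has this form.

\begin{corollary}
\label{Cor:MLE}
In the setting of Theorem~\ref{Thm:Hard}, let $n\geq d^{1+5a}$. With probability tending to one, any given polynomial-time algorithm fails to produce a candidate with either of the following properties:
\begin{enumerate}
\item its log-likelihood is at least $\sup\ell^n-d^{1-2a}$;
\item its density $|\det\tilde W|\prod_j\tilde f_j(\tilde w_j^\T x)$ is within total variation distance $1/4$ of the true density.
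\end{enumerate}
\end{corollary}

Under (LWE), then, no polynomial-time algorithm for log-concave ICA can be guaranteed to reach the global maximum, even on data from a correctly specified and identifiable model. Nor can the moment conditions of \citet{KCR} simply be dropped if the running time is to be polynomial in $d$.

\section{Proofs}
\label{Sec:Proofs}

We begin with two auxiliary results. The first turns approximate independence into approximate invariance under a reflection. This is useful because reflections can be composed. For an invertible $k\times k$ matrix $M$, define a linear map on $\bR^k\times\bR^k$ by
\[
\Theta_M(x,x')=\Bigl(\frac{x+x'}2+M\frac{x-x'}2,\ \frac{x+x'}2-M\frac{x-x'}2\Bigr).
\]
Given a random vector $\xi$ in $\bR^k$ and an independent copy $\xi'$, let
\[
\lambda(M)=\wn{\Lcal(\Theta_M(\xi,\xi'))-\Lcal(\xi,\xi')}.
\]

\begin{lemma}
\label{Lem:Length}
We have $\lambda(MM')\leq\lambda(M)+\lambda(M')$. Moreover, if $B$ is invertible, $B\xi=(U,V)\in\bR\times\bR^{k-1}$ and $R=B^{-1}\diag(1,-1,\ldots,-1)B$, then
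\[
\dep(U,V)\leq\lambda(R)\leq4\dep(U,V).
\]
\end{lemma}

\begin{prooftitle}{of Lemma~\ref{Lem:Length}}
The first claim follows from $\Theta_{MM'}=\Theta_M\Theta_{M'}$, the triangle inequality and the invariance of the norm under invertible linear maps. In the coordinates given by $B$, the map $\Theta_R$ sends $(U,V,U',V')$ to $(U,V',U',V)$. Projecting onto the first two entries gives the lower bound. By~\eqref{Eq:Product}, $\Lcal(U,V,U',V')$ is within $2\dep(U,V)$ of the product of its four marginals. That product is invariant under the exchange, which gives the upper bound.
\end{prooftitle}

The second result is Theorem~\ref{Thm:Two} for angles bounded away from zero. Its proof argues by compactness and linearisation, in the manner of \citet{BE}. Step~1 adapts the argument of \citet{Fernique}, and Step~4 is in the spirit of the composition method of \citet{Bergstrom}.

\begin{prop}
\label{Prop:Fixed}
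Let $S$ and $Z$ be independent, let $\theta\in[\pi/8,\pi/4]$, and put $c=\cos\theta$, $s=\sin\theta$, $U=cS+sZ$ and $V=-sS+cZ$. Then $\kappa(S)\leq C\dep(U,V)$.
\end{prop}

\begin{prooftitle}{of Proposition~\ref{Prop:Fixed}}
Write $\epsilon=\dep(U,V)$. Note that $S=cU-sV$, $Z=sU+cV$ and $1/3\leq s\leq c\leq0.93$. Translating $(S,Z)$, or multiplying it by a positive scalar, changes neither $\epsilon$ nor $\kappa(S)$.

\emph{Step 1: compactness.} Translate so that $S$ and $Z$ have median zero. Let $T(t)=\bP(\|(S,Z)\|>t)$ and $\tau=\min\{t\geq0:T(t)\leq1/6\}$. If $|U|\leq t$ and $|V|>6t$, then $|S|>t$ and $|Z|>t$. The former event is a union of two half-strips, each a difference of two nested wedges. Hence, for $t\geq\tau$,
\[
\tfrac56\,\bP(|V|>6t)\leq\bP(|U|\leq t)\,\bP(|V|>6t)\leq T(t)^2+4\epsilon.
\]
The same holds with $U$ and $V$ exchanged, so $T(9t)\leq\frac{12}5\{T(t)^2+4\epsilon\}\leq T(t)/2+10\epsilon$. By induction,
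\begin{equation}
\label{Eq:Fernique}
T(9^k\tau)\leq2^{-k}+20\epsilon,\qquad k=0,1,\ldots.
\end{equation}
In particular, if $\tau=0$ then $\kappa(S)\leq T(0)\leq20\epsilon$.

Suppose the proposition is false. Then there are $S_n,Z_n,\theta_n$ with $\kappa(S_n)>n\epsilon_n$, so $\epsilon_n\to0$. For $n\geq20$ we have $\tau_n>0$, and we rescale so that $\tau_n=1$. By~\eqref{Eq:Fernique} the sequence $(S_n,Z_n)$ is tight. Passing to a subsequence, it converges in distribution and $\theta_n\to\theta$. Both the limit and its rotation through $\theta$ have independent coordinates. By the Darmois--Skitovich theorem the limit is Gaussian, and its two variances are equal because the rotated coordinates are uncorrelated. Its medians are zero, and it gives mass at least $1/6$ to $\{x:\|x\|\geq1/2\}$. It is therefore $N(0,\sigma^2I_2)$ with $\sigma>0$, and the distribution functions of $S_n,Z_n,U_n,V_n$ converge uniformly.

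Let $Y$ stand for any of the four symbols $S,Z,U,V$, and put $\mu_{Y,n}=\Lcal(Y_n)$. For $m\in\bR^2$ and $\sigma>0$, let $\Delta_n(m,\sigma)$ be the largest of the four distances, in the norm $\wn{\cdot}$, between $\mu_{Y,n}$ and the law of the corresponding linear form under $N(m,\sigma^2I_2)$. Its infimum over $(m,\sigma)$ tends to zero and is at least $\kappa(S_n)>0$. After translating and rescaling again, we may assume that $\Delta_n:=\Delta_n(0,1)$ is at most twice this infimum. Thus
\begin{equation}
\label{Eq:Delta}
\Delta_n\to0,\qquad\epsilon_n=o(\Delta_n).
\end{equation}
Put $h_{Y,n}=\mu_{Y,n}-\gamma$ and $H_{Y,n}(x)=h_{Y,n}((-\infty,x])$.

\emph{Step 2: tails.} We claim that~\eqref{Eq:Delta} implies
\begin{equation}
\label{Eq:Tail}
|H_{Y,n}(x)|/\Delta_n\leq6\Phi(1-|x|/3)+o(1),\quad\text{uniformly in }x.
\end{equation}
We suppress $n$. For $x\geq0$, let $B=(x,\infty)\times[-1,1]$, and let $B'$ be its image under the rotation. Since $\gamma\otimes\gamma$ is rotation invariant, the two numbers
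\[
h_S((x,\infty))\mu_Z([-1,1])+\gamma((x,\infty))h_Z([-1,1])\quad\text{and}\quad(h_U\otimes\mu_V)(B')+(\gamma\otimes h_V)(B')
\]
differ by at most $2\epsilon$. The sections of $B'$ are intervals, and its points $(u,v)$ satisfy $u\geq x/3-1$ and $v\leq1-x/3$. The second number is therefore at most $2\Delta\Phi(1-x/3)+\Delta^2$ in absolute value. Eventually $\mu_Z([-1,1])\geq1/2$, and then
\[
|H_S(x)|\leq6\Delta\Phi(1-x/3)+2\Delta^2+4\epsilon.
\]
For $x<0$, use $(-\infty,x]\times[-1,1]$. The argument used only that one product measure is within $\epsilon$ of a rotation of another, so it applies equally to $Z$, $U$ and $V$.

\emph{Step 3: linearisation.} Along a further subsequence, $H_{Y,n}/\Delta_n\to H_Y$ weak-$*$ in $L^\infty(\bR)$, where $H_Y$ has Gaussian decay by~\eqref{Eq:Tail}. The distribution function of $(\mu_{S,n}\otimes\mu_{Z,n}-\gamma\otimes\gamma)/\Delta_n$ is uniformly bounded, and converges weak-$*$ to $H_S(x)\Phi(z)+\Phi(x)H_Z(z)$, because the quadratic term is $O(\Delta_n)$. The same holds for $(U,V)$. The distribution function of $\Lcal(U_n,V_n)-\mu_{U,n}\otimes\mu_{V,n}$ is uniformly $o(\Delta_n)$. Integrating by parts against smooth, compactly supported functions, we conclude that the rotation through $\theta$ carries the tempered distribution $H_S'\otimes\gamma+\gamma\otimes H_Z'$ to $H_U'\otimes\gamma+\gamma\otimes H_V'$.

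Write the Fourier transform of $H_Y'$ as $\psi_Y(t)e^{-t^2/2}$. Then $\psi_Y$ is smooth, $\psi_Y(0)=0$, $\psi_Y(-t)=\overline{\psi_Y(t)}$, and
\[
\psi_S(cu-sv)+\psi_Z(su+cv)=\psi_U(u)+\psi_V(v),\qquad u,v\in\bR.
\]
Applying $\partial^2/\partial u\,\partial v$ gives $\psi_S''(x)=\psi_Z''(z)$ for all $x$ and $z$. Hence $\psi_Y(t)=im_Yt-\alpha t^2$, with real coefficients, a common $\alpha$, $m_U=cm_S+sm_Z$ and $m_V=-sm_S+cm_Z$. These are precisely the first-order changes produced by shifting and dilating $N(0,I_2)$. That is, with $m=(m_S,m_Z)$, the distribution function of the linear form $Y$ under $N(\Delta_nm,(1+\alpha\Delta_n)^2I_2)$ is $\Phi+\Delta_nH_Y+o(\Delta_n)$, uniformly.

Translate and rescale once more, so that this Gaussian law becomes $N(0,I_2)$. The new value of $\Delta_n$ is at most a constant multiple of the old one and, by near-minimality, at least half of it. So~\eqref{Eq:Delta} persists, and with it~\eqref{Eq:Tail}. Since translations and dilations act continuously on $L^1(\bR)$, we now have $H_{Y,n}/\Delta_n\to0$ weak-$*$ for each $Y$. It follows that
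\begin{equation}
\label{Eq:Low}
\wn{h_{Y,n}*N(0,\sigma^2)}=o(\Delta_n),\quad\text{uniformly for }\sigma\text{ in compact subsets of }(0,\infty).
\end{equation}
Indeed, the distribution function of this measure at $x$ is the integral of $H_{Y,n}$ against the $N(x,\sigma^2)$ density. For bounded $x$ these densities form a relatively compact subset of $L^1(\bR)$, and large $|x|$ is dealt with by~\eqref{Eq:Tail}.

\emph{Step 4: fine scales.} Again we suppress $n$. Each of the four laws $\mu_Y$ is within $\epsilon$ of the law of a sum $\pm cY_1\pm sY_2$, where $Y_1$ and $Y_2$ are independent and have laws among the four. Choose $Y$ with $\wn{h_Y}=\Delta$ and iterate $r$ times, where $r$ is a constant to be fixed below. By~\eqref{Eq:Product}, $\wn{\mu_Y-\mu}\leq2^r\epsilon$, where
\[
\mu=\Lcal\biggl(\sum_{l=1}^Na_lY_l\biggr),\qquad N=2^r,\qquad\sum_la_l^2=1,\qquad3^{-r}\leq|a_l|\leq0.93^r,
\]
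and the $Y_l$ are independent with laws among the four. Put $\mu_l=\Lcal(a_lY_l)$, $\gamma_l=N(0,a_l^2)$ and $h_l=\mu_l-\gamma_l$. Then
\[
\mu-\gamma=\sum_{l=1}^N\mu_1*\cdots*\mu_{l-1}*h_l*\gamma_{l+1}*\cdots*\gamma_N.
\]
Each term with $l<N$ has norm $o(\Delta)$ by~\eqref{Eq:Low}. In the last term, write $\mu_{N-1}=\gamma_{N-1}+h_{N-1}$; the first part again contributes $o(\Delta)$. Let $\chi$ be a smooth, even probability density supported on $[-1,1]$, let $\chi_b=b^{-1}\chi(\cdot/b)$, and take $b=\Delta/8$. By~\eqref{Eq:Product},
\begin{equation}
\label{Eq:Smoothed}
\wn{(\mu-\gamma)*\chi_b}\leq o(\Delta)+\Delta\,\|h_{N-1}*\chi_b\|_1.
\end{equation}
By scaling, $\|h_{N-1}*\chi_b\|_1=\|h*\chi_{b'}\|_1$, where $h$ is one of the four measures $h_Y$ and $b'=b/|a_{N-1}|\to0$. Integration by parts bounds the density $h*\chi_{b'}$ in absolute value by $\Delta\|\chi'\|_1/b'\leq8\|\chi'\|_1\,0.93^r$. This density has integral zero and is at least $-\phi*\chi_{b'}$. Therefore
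\[
\limsup_{n\to\infty}\|h*\chi_{b'}\|_1\leq2\int\min\bigl\{8\|\chi'\|_1\,0.93^r,\ \phi(x)\bigr\}\,dx,
\]
and we fix $r$ so that the right-hand side is less than $1/8$.

Finally, any distribution function $F$ satisfies $(F*\chi_b)(x-b)\leq F(x)\leq(F*\chi_b)(x+b)$, while $\Phi(x+2b)-\Phi(x)\leq b$. Hence $d_{\mathrm K}(\mu,\gamma)\leq\wn{(\mu-\gamma)*\chi_b}+b$. Together with~\eqref{Eq:Smoothed}, this gives
\[
\Delta\leq2^r\epsilon+2d_{\mathrm K}(\mu,\gamma)\leq o(\Delta)+\Delta/4+\Delta/4,
\]
a contradiction.
\end{prooftitle}

\begin{prooftitle}{of Theorem~\ref{Thm:Two}}
Let $\delta(\theta)$ denote the dependence in the statement. It has period $\pi/2$, and replacing $Z$ by $-Z$ reverses the sign of $\theta$, so we may assume $0<\theta\leq\pi/4$. Apply Lemma~\ref{Lem:Length} with $\xi=(S,Z)$. The matrix $R$ associated with the angle $\theta$ is the reflection $R_\theta$ in the line through $(\cos\theta,\sin\theta)$. Since $S$ and $Z$ are independent, $\lambda(R_0)=0$. Moreover $R_{m\theta}=(R_\theta R_0)^mR_0$, so
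\[
\delta(m\theta)\leq\lambda(R_{m\theta})\leq m\lambda(R_\theta)\leq4m\delta(\theta).
\]
For $m=\lfloor\pi/(4\theta)\rfloor$ we have $m\theta\in[\pi/8,\pi/4]$. Proposition~\ref{Prop:Fixed} then gives $\kappa(S)\leq C\delta(\theta)/\theta$, and $\sin2\theta\leq2\theta$.
\end{prooftitle}

\begin{prooftitle}{of Theorem~\ref{Thm:General}}
Take $c_0=1/(2C_1)$. For $J\subseteq\{1,\ldots,d\}$, put $p_J=\sum_{i\in J}(G^{-1})_{ji}G_{ij}$. Then
\[
\sum_{i\in J}(G^{-1})_{ji}(GS)_i=p_JS_j+Y_J,\qquad\sum_{i\notin J}(G^{-1})_{ji}(GS)_i=(1-p_J)S_j-Y_J,
\]
where $Y_J$ is a linear combination of the sources other than $S_j$. The dependence between these two variables is at most $\delta$. If $p_J=\cos^2\theta$ with $\theta\in(0,\pi/2)$, they are non-zero multiples of the two forms in Theorem~\ref{Thm:Two} for the independent pair $S_j$ and $Y_J/(\cos\theta\sin\theta)$. In that case
\begin{equation}
\label{Eq:Angle}
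2\sqrt{p_J(1-p_J)}=\sin2\theta\leq C_1\delta/\kappa_j\leq1/2.
\end{equation}
So no $p_J$ lies in $(0.1,0.9)$. As $J$ grows from $\emptyset$ to $\{1,\ldots,d\}$ one index at a time, $p_J$ passes from $0$ to $1$. Hence there is an $i$ with $p:=p_{\{i\}}\geq0.8$. In particular $G_{ij}\neq0$, and $Y:=Y_{\{i\}}=pN$, where $N=\sum_{k\neq j}G_{ik}S_k/G_{ij}$.

Fix $l\neq i$, and put $b=G_{lj}$, $Z=\sum_{k\neq j}G_{lk}S_k$ and $\xi=(S_j,Y,Z)$. Since $S_j$ is independent of $(Y,Z)$, the matrix $R_0=\diag(1,-1,-1)$ has $\lambda(R_0)=0$. Next apply Lemma~\ref{Lem:Length} with
\[
U=pS_j+Y,\qquad V=\bigl((1-p)S_j-Y,\ bS_j+Z\bigr).
\]
The matrix $B$ has determinant $-1$, and $\dep(U,V)\leq\delta$, so $\lambda(R)\leq4\delta$. Write $x=2p-1$ and $M=R_0R$. Direct calculation and induction, using $x^2-1=2p(x-1)$, give
\[
M=\begin{pmatrix}x&2&0\\p(x-1)&x&0\\2bp&2b&1\end{pmatrix},\qquad
M^m=\begin{pmatrix}v_m&2u_m&0\\p(x-1)u_m&v_m&0\\2bpu_m&*&1\end{pmatrix},
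\]
where $u_1=1$, $v_1=x$, $u_{m+1}=v_m+xu_m$ and $v_{m+1}=xv_m+(x^2-1)u_m$.

If $p\geq1$, then $x\geq1$, $v_m\geq1$ and $u_m\geq m$. Otherwise $x=\cos2\theta$ with $\theta\in(0,\pi/4)$, and $u_m=\sin(2m\theta)/\sin2\theta$. When $m\delta\leq c_0\kappa_j$, \eqref{Eq:Angle} gives $2m\theta\leq(\pi/2)m\sin2\theta\leq\pi/4$, so $u_m\geq2m/\pi$. In both cases $pu_m\geq m/2$.

By Lemma~\ref{Lem:Length}, the law of $\xi^*=(\xi+\xi')/2+M^m(\xi-\xi')/2$ is within $4m\delta$ of that of $\xi$. The first coordinate of $\xi^*$ is $pu_mN$ plus a function of $(S_j,\xi')$, which is independent of $N$. Thus
\[
Q(S_j;t)-4m\delta\leq Q(\xi_1^*;t)\leq Q(pu_mN;t)\leq Q(N;2t/m),
\]
which is~\eqref{Eq:Row}. The third coordinate is $pu_mbS_j$ plus a function of $(Y,Z,\xi')$, and~\eqref{Eq:Col} follows in the same way. For later use, we record that the case $m=1$ gives
\begin{equation}
\label{Eq:One}
\wn{\Lcal\bigl(p(S_j+N)+(1-p)S_j'-pN'\bigr)-\Lcal(S_j)}\leq4\delta,
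\end{equation}
where $(S_j',N')$ is an independent copy of $(S_j,N)$.
\end{prooftitle}

\begin{prooftitle}{of Corollary~\ref{Cor:Loss}}
1. We use the Kolmogorov--Rogozin inequality \citep{Rogozin}: for independent $Y_k$ and $0<t_k\leq\tau$,
\[
Q\Bigl(\sum_kY_k;\tau\Bigr)\leq C\tau\Bigl[\sum_kt_k^2\{1-Q(Y_k;t_k)\}\Bigr]^{-1/2}.
\]
Let $m=\lfloor\min(c_0,1/8)\beta\kappa_j/\delta\rfloor$; if $\delta=0$, let $m$ be arbitrarily large. If $m=0$ the claim is trivial, as $r_j\leq1$. Otherwise take $i$ from Theorem~\ref{Thm:General}, and put $a_k=G_{ik}/G_{ij}$, $N=\sum_{k\neq j}a_kS_k$ and $\tau=2L/m$. By~\eqref{Eq:Row} and~\eqref{Eq:Scale}, $Q(N;\tau)\geq1-3\beta/2$. Hence $Q(a_kS_k;\tau)>1-2\beta$ for each $k\neq j$, which forces $t_k:=|a_k|/L\leq\tau$. Applying the inequality to the terms with $a_k\neq0$, we obtain
\[
\tan\angle(g_i,e_j)=\Bigl(\sum_{k\neq j}a_k^2\Bigr)^{1/2}\leq\frac{C\tau L}{\beta^{1/2}}\leq\frac{CL^2\delta}{\beta^{3/2}\kappa_j}.
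\]

2. Since $S_j$ has an atom and is not constant, $\kappa_j>0$; assume $\delta\leq c_0\kappa_j$. Let $B$ be the finite set of atoms of largest mass. There is $\alpha>0$ such that every point outside $B$ has mass smaller by at least $\alpha$. Any other set of $|B|$ points therefore has probability at most $\bP(S_j\in B)-\alpha$. Let $S^*$ be the first variable in~\eqref{Eq:One}. Given $(S_j',N',N)$, the event $S^*\in B$ says that $S_j$ lies in a certain set of $|B|$ points. For fixed $(S_j',N')$, that set equals $B$ for at most one value of $N$. Therefore
\[
\bP(S_j\in B)-4|B|\delta\leq\bP(S^*\in B)\leq\bP(S_j\in B)-\alpha\{1-Q(N;0)\}.
\]
If $a_k\neq0$ for some $k\neq j$, then $Q(N;0)\leq Q(S_k;0)\leq1-2\beta$, so $\delta\geq\alpha\beta/(2|B|)$.

3. We may assume that $\delta$ is small and that $S_1,\ldots,S_{d-1}$ are non-Gaussian. By the proof of part~1, row $i(j)$ makes an angle $O(\delta)$ with $e_j$ for each $j<d$, so these rows are distinct. Let $l$ be the remaining row, scaled to unit length, and choose $t$ with $\bP(\|S\|\leq t/2)\geq1-\beta$. For $j<d$ and $m$ as in part~1, \eqref{Eq:Col} gives $Q(G_{lj}S_j;2t/m)>1-2\beta$. Hence $|G_{lj}|\leq2tL/m=O(\delta)$, and so $r_d(G)=O(\delta)$.
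\end{prooftitle}

\begin{prooftitle}{of Theorem~\ref{Thm:Upper}}
Half-spaces in $\bR^d$ have Vapnik--Chervonenkis dimension $d+1$, so by Sauer's lemma the wedges have dimension at most $Cd$. The expected uniform deviation of an empirical distribution over a class of dimension $v$ is at most $C\sqrt{v/n}$ \citep[Theorem~8.3.23]{Vershynin}. Together with the bounded differences inequality, this gives
\begin{equation}
\label{Eq:VC}
\bP\bigl(\wn{\hat P^n-P}\leq C\epsilon\bigr)\geq1-e^{-s}.
\end{equation}
Since $D(A^{-1};P)=0$, two applications of~\eqref{Eq:Lip} yield
\[
D(\hat WA;\Lcal(S))=D(\hat W;P)\leq D(A^{-1};\hat P^n)+3\wn{\hat P^n-P}\leq6\wn{\hat P^n-P}.
\]
The three statements now follow from Corollary~\ref{Cor:Loss}, taking $s=b_jn$ for the second.
\end{prooftitle}

\begin{prooftitle}{of Lemma~\ref{Lem:Ripple}}
The first claim follows from $\int x^2\phi(x)\cos\omega x\,dx=(1-\omega^2)e^{-\omega^2/2}$. The second follows from $\rho\leq1/16$ and
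\[
(\log f)''(x)+1=-\rho\omega^2(\rho+\cos\omega x)/(1+\rho\cos\omega x)^2.
\]
Let $\mu=\Lcal(Y)$. We have $f(x)-\phi(x)=\rho\phi(x)(\cos\omega x-e^{-\omega^2/2})/(1+\rho e^{-\omega^2/2})$, so integration by parts gives $d_{\mathrm K}(\mu,\gamma)\leq C\rho/\omega$. Now let $\nu$ be Gaussian with $d_{\mathrm K}(\mu,\nu)\leq\rho/\omega$. Then $d_{\mathrm K}(\nu,\gamma)\leq C\rho/\omega$. For large $\omega_0$, the mean and variance of $\nu$ are therefore within $C\rho/\omega$ of $0$ and $1$, and its density is uniformly within $C\rho/\omega$ of $\phi$. On $I=[-1/\omega,1/\omega]$ we thus have $|\nu(I)-\gamma(I)|\leq C\rho/\omega^2$, whereas $\mu(I)-\gamma(I)\geq\rho/(4\omega)$. For large $\omega_0$ this gives $2d_{\mathrm K}(\mu,\nu)\geq\rho/(8\omega)$.
\end{prooftitle}

\begin{prooftitle}{of Theorem~\ref{Thm:Minimax}}
The upper bound follows by integrating the tail bound in Theorem~\ref{Thm:Upper}. For the lower bound, give every source the density $f=f_{\rho,\omega_0}$ with $\rho=\omega_0\kappa/c_1$. For small $\kappa_0$, Lemma~\ref{Lem:Ripple} applies and $\kappa_j\geq\kappa$. Condition~\eqref{Eq:Scale} holds because $f\leq1$ and $\bE S_j^2\leq1$. For $h\perp e_1$, let $A_h=\exp(he_1^\T-e_1h^\T)$ and $P_h=\Lcal(A_hS)$. We claim that
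\begin{equation}
\label{Eq:KL}
\KL(P_h,P_0)\leq C\kappa^2\|h\|^2.
\end{equation}

Write $h=\theta v$ with $\|v\|=1$, and let $K=ve_1^\T-e_1v^\T$ and $\Gamma(x)=\sum_j\log(f/\phi)(x_j)$. The divergence equals $\psi(\theta)=\bE\{\Gamma(S)-\Gamma(e^{\theta K}S)\}$. This is smooth and non-negative, so $\psi(0)=\psi'(0)=0$. Put
\[
\Lambda(x)=\nabla\Gamma(x)^\T Kx=x_1\,v^\T\nabla\Gamma(x)-(v^\T x)\,e_1^\T\nabla\Gamma(x).
\]
The vector field $x\mapsto Kx$ is divergence-free, and $\Lambda$ is the derivative along it of the log-density of $S$. Integration by parts therefore gives $\psi''(\theta)=\bE\{\Lambda(S)\Lambda(e^{\theta K}S)\}$. The four factors in the last expression for $\Lambda$ are odd functions, with Lipschitz constants at most $1$, $C\kappa$, $1$ and $C\kappa$, and they remain so after composition with a rotation. The law of $S$ is symmetric, and its negative log-density has Hessian at least $I/2$. Under such a law, centred $1$-Lipschitz functions are sub-Gaussian with a universal constant \citep{Ledoux}, and so have bounded fourth moments. H\"older's inequality gives $|\psi''|\leq C\kappa^2$, proving~\eqref{Eq:KL}.

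For $\theta\in(0,1/2]$, choose a $\theta/16$-separated subset $\mathcal H$ of $\{h\perp e_1:\|h\|\leq\theta\}$ with $|\mathcal H|\geq16^{d-1}$. The lines through the vectors $A_he_1=e_1\cos\|h\|+(h/\|h\|)\sin\|h\|$, for $h\in\mathcal H$, are at angles at least $\theta/32$ from one another. Now $r_1(\tilde WA_h)=\min_i\sin\angle(\tilde w_i,A_he_1)$. For any matrix $\tilde W$, the inequality $r_1(\tilde WA_h)<\sin(\theta/64)$ therefore holds for at most $d$ elements of $\mathcal H$. Suppose that $h$ is uniform on $\mathcal H$ and the observations have law $\tilde P_h$. By Fano's inequality for lists of size $d$, the probability that the inequality holds is at most
\begin{equation}
\label{Eq:Fano}
\frac{n\max_h\KL(\tilde P_h,P_0)+\log2}{\log(|\mathcal H|/d)}\leq\frac{n\max_h\KL(\tilde P_h,P_0)+\log2}{3(d-1)\log2}.
\end{equation}
First take $\tilde P_h=P_h$ and $\theta=\min\{1/2,c_3\sqrt{d/n}/\kappa\}$. For small $c_3$, \eqref{Eq:KL} makes~\eqref{Eq:Fano} at most $2/3$. Next, if $\eta>0$, take $\tilde P_h=P_0$ and $\theta=\min\{1/2,c_3\eta/\kappa\}$. This is a permissible contamination by~\eqref{Eq:KL} and Pinsker's inequality, and~\eqref{Eq:Fano} is at most $1/3$. In each case the maximum risk is at least $\sin(\theta/64)/3$, and the larger of the two bounds gives the result.
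\end{prooftitle}

\begin{prooftitle}{of Theorem~\ref{Thm:Hard}}
By Lemma~\ref{Lem:Ripple}, the non-Gaussianity of $f$ is at least $c_1k^{-6}/4$, which exceeds $d^{-a}$ for large $d$. Polynomials in $d$ are polynomially bounded in $k$. Call a quantity \emph{negligible} if it is $O(e^{-ck})$ for some $c>0$; a sum of polynomially many such errors is again negligible. Let $\varphi$ be the $N(0,k)$ density, or a product of such densities when its argument is a vector. By Poisson summation, uniformly in $y\in\bR$ and $|\nu|\leq1/2$,
\begin{equation}
\label{Eq:Poisson}
\sum_{u\in\bZ}e^{2\pi i\nu u}\varphi(y-u)=\sum_{l\in\bZ}e^{2\pi i(\nu+l)y-2\pi^2k(\nu+l)^2}=e^{2\pi i\nu y-2\pi^2k\nu^2}+O(e^{-k}).
\end{equation}
We shall transform LWE pairs into an ICA sample, in such a way that uniform pairs become a Gaussian sample.

\emph{Step 1: a density on the torus.} Given a pair $(u,b)$, accept it with probability $\{1+\cos(2\pi b/q)\}/2$. If it is accepted, output $z=(u+\zeta)/q\bmod1$, where $\zeta\sim N(0,kI_k)$. Under both hypotheses the acceptance probability is $1/2$. For LWE pairs with secret $t$, the density of $z$ on $[0,1)^k$ is
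\[
\sum_{u\in\bZ^k}\{1+\alpha_0\cos(2\pi u^\T t/q)\}\varphi(qz-u),\qquad\alpha_0=\bE\cos(2\pi e/q).
\]
By~\eqref{Eq:Poisson}, this differs uniformly by a negligible amount from
\[
g(z)=1+\alpha\cos(2\pi t^\T z),\qquad\alpha=\alpha_0e^{-2\pi^2k^2/q^2}.
\]
The number $\alpha$ does not depend on $t$ and tends to one, so we may assume $\alpha\geq1/2$. For uniform pairs, the same calculation gives $g=1$. At negligible cost in total variation, we may therefore assume access to polynomially many independent points with density exactly $g$, which we extend periodically to $\bR^k$.

\emph{Step 2: a random linear map.} Partition $\{1,\ldots,d\}$ into blocks $I_1,\ldots,I_k$, each of size at least $m=\lfloor d/k\rfloor\geq k$. Let $E_t$ be the diagonal matrix equal to $t_l$ on block $I_l$. Draw a Haar orthogonal matrix $O$, once and for all, and put $W=OE_t$. Then $W$ is Haar distributed. The reduction knows $O$ but not $W$.

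For each observation, draw a fresh set $J\subseteq\{1,\ldots,d\}$ that contains each index independently with probability $\rho/\alpha$. Define $B:\bR^d\to\bR^{J\times\{1,\ldots,k\}}$ by
\[
(Bx)_{jl}=\frac{\omega}{2\pi}\sum_{i\in I_l}O_{ji}x_i.
\]
Writing $(Bx)_j\in\bR^k$ for the $j$th row of this array, we have
\begin{equation}
\label{Eq:Key}
2\pi t^\T(Bx)_j=\omega w_j^\T x.
\end{equation}
Call $J$ \emph{good} if $BB^\T-kI$ is positive definite, or if $J$ is empty. We check that this fails with negligible probability. Since $\bE|J|\leq d/(2k^4)$, Chernoff's bound shows that $\bP(|J|>m/4)$ is negligible. Given $J$ with $1\leq|J|\leq m/4$, the rows of $O$ indexed by $J$ are distributed as $(\Xi\Xi^\T)^{-1/2}\Xi$, where $\Xi$ is a $|J|\times d$ standard Gaussian matrix. The singular values of an $s\times N$ standard Gaussian matrix with $s\leq N$ lie within $\sqrt s+y$ of $\sqrt N$ with probability at least $1-2e^{-y^2/2}$ \citep{DS}. Except with negligible probability, then, $\Xi$ has norm at most $3\sqrt d$, and each of its $k$ column blocks has smallest singular value at least $\sqrt m/4$. The matrix $BB^\T$ is block diagonal in $l$, so its smallest eigenvalue is at least $(\omega/2\pi)^2m/(144d)$. This is of order $k^3$, and exceeds $k$ for large $d$.

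\emph{Step 3: generating an observation.} If $J$ is empty or not good, output a standard Gaussian vector. Otherwise take fresh points $z=(z_j)_{j\in J}$ from Step~1, and proceed as follows:
\begin{itemize}
\item draw $y_0\sim N(0,BB^\T-kI)$;
\item draw $y\in z+\bZ^{J\times\{1,\ldots,k\}}$ with probabilities proportional to $\varphi(y-y_0)$;
\item draw $x$ from $N(0,I_d)$ conditioned on $Bx=y$, and output it.
\end{itemize}
The second operation is the randomised rounding of \citet{Peikert}, and is performed one coordinate at a time. All three take polynomial time. By~\eqref{Eq:Poisson} with $\nu=0$, the normalising sum in the rounding is uniformly within a negligible amount of one. Up to such a factor, the density of $y$ given $y_0$ is therefore $\varphi(y-y_0)\prod_{j\in J}g(y_j)$, and the density of $y$ with respect to $N(0,BB^\T)$ is $\prod_{j\in J}g(y_j)$. By~\eqref{Eq:Key}, for LWE pairs the density of $x$ is, again up to such a factor,
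\[
\prod_{j=1}^d\phi(w_j^\T x)\prod_{j\in J}\{1+\alpha\cos(\omega w_j^\T x)\}.
\]
The average of this expression over all $J$, good or not, equals
\[
\prod_{j=1}^d\phi(w_j^\T x)\{1+\rho\cos(\omega w_j^\T x)\}=(1+\rho e^{-\omega^2/2})^d\prod_{j=1}^df(w_j^\T x).
\]
Thus, given $(O,t)$, the part of the law of $x$ that comes from good $J$ has density at most $(1+\epsilon)\prod_jf(w_j^\T x)$, with $\epsilon$ negligible. The total variation distance from the law of $x$ to this ICA density is then at most $\epsilon+\bP(J\text{ is not good}\mid O)$, whose expectation is negligible. For uniform pairs, the same argument with $g=1$ gives $N(0,I_d)$ instead.

\emph{Step 4: conclusion.} Repeat the construction $n$ times. Up to negligible error in the joint law with $O$, LWE pairs produce the sample in the theorem, while uniform pairs produce a standard Gaussian sample independent of $O$. By (LWE), the two cannot be distinguished in polynomial time, even by a test that is given $O$. This proves part~1. For part~2, such a test can compute
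\[
T=\max_j\sum_{l=1}^k\Bigl|\sum_{i\in I_l}O_{ji}\hat v_i\Bigr|=\max_j\max_{t'\in\{-1,1\}^k}|(OE_{t'}\hat v)_j|.
\]
In the Gaussian case $\hat v$ is independent of $O$, so each $OE_{t'}\hat v$ is uniform on the sphere, and
\[
\bP(T\geq d^{a-1/2})\leq2^{k+1}d\exp(-d^{2a}/2)\to0.
\]
The same probability must therefore tend to zero in the ICA case, where $T\geq\max_j|w_j^\T\hat v|$.
\end{prooftitle}

\begin{prooftitle}{of Corollary~\ref{Cor:MLE}}
In each case, we show that an algorithm that succeeds with non-vanishing probability gives a test contradicting part~1 of Theorem~\ref{Thm:Hard}.

1. Let $H=-\int\phi\log\phi$. By Lemma~\ref{Lem:Ripple} and Pinsker's inequality,
\[
\int f\log f=\KL(f,\phi)+\int f\log\phi\geq2d^{-2a}-H.
\]
At the true parameters, $\ell^n$ has variance $O(d/n)$. For the ICA sample, therefore, $\sup\ell^n\geq-dH+2d^{1-2a}-o_p(1)$.

Now consider a Gaussian sample. We may take the rows of the matrix to have unit length, and then its log-determinant term is at most zero by Hadamard's inequality. By~\eqref{Eq:VC}, with probability tending to one, the empirical distribution $\nu$ of the projection onto every unit vector satisfies $\wn{\nu-\gamma}\leq\epsilon:=C\sqrt{d/n}$. Let $\tilde f$ be a log-concave density with maximum $M$ at $x_0$. If $\tilde f(x)=Me^{-u}$, integrating between $x_0$ and $x$ gives $1\geq M|x-x_0|\int_0^1e^{-us}\,ds\geq M|x-x_0|/(1+u)$. Hence $\log\tilde f(x)\leq\log M+1-M|x-x_0|$. As $\nu([x_0-1,x_0+1])\leq3/4$ for large $d$, we obtain $\int\log\tilde f\,d\nu\leq\log M+1-M/4$. This is less than $-H$ unless $M\leq C$.

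If $M\leq C$, put $\bar f=\max(\tilde f,1/n)$. The upper level sets of $\log\bar f$ are intervals, and its range has length at most $\log(Cn)$. Using also $\log y\leq2(\sqrt y-1)$, we find that
\begin{align*}
\int\log\tilde f\,d\nu\leq\int\log\bar f\,d\gamma+\epsilon\log(Cn)&\leq-H+2\Bigl\{\int(\bar f\phi)^{1/2}-1\Bigr\}+\epsilon\log(Cn)\\
&\leq-H+Cn^{-1/2}+\epsilon\log(Cn).
\end{align*}
Since $n\geq d^{1+5a}$, it follows that $\sup\ell^n\leq-dH+o(d^{1-2a})$ with probability tending to one. The required test rejects Gaussianity when the algorithm returns a candidate with log-likelihood above $-dH+d^{1-2a}/2$.

2. Let $P$ be the true law and $\gamma_d=N(0,I_d)$. The total variation distance between $f$ and $\phi$ is at least $d^{-a}$, so the Hellinger affinity between $P$ and $\gamma_d$ is at most $(1-d^{-2a})^{d/2}\to0$. Their total variation distance therefore tends to one. Let $\tilde P$ be the law of the candidate, and let $B$ be the set on which its density exceeds that of $\gamma_d$. If $\tilde P$ is within $1/4$ of $P$, then
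\[
P(B)-\gamma_d(B)\geq\tilde P(B)-\gamma_d(B)-1/4\geq1/2-o(1).
\]
Take $d$ further observations, and simulate $d$ standard Gaussian vectors. Reject Gaussianity if the proportions of these two sets that fall in $B$ differ by more than $1/4$. For Gaussian data this has probability tending to zero. For ICA data, its probability is at least the success probability of the algorithm minus $o(1)$.
\end{prooftitle}

\begin{thebibliography}{99}

\bibitem[{Anderson et al.(2015)}]{AGNR}
Anderson, J., Goyal, N., Nandi, A. and Rademacher, L. (2015) Heavy-tailed independent component analysis. In \emph{Proc. 56th IEEE Symposium on Foundations of Computer Science}.

\bibitem[{Auddy and Yuan(2023)}]{AY}
Auddy, A. and Yuan, M. (2023) Large dimensional independent component analysis: statistical optimality and computational tractability. arXiv:2303.18156.

\bibitem[{Bach and Jordan(2002)}]{BJ}
Bach, F. and Jordan, M. I. (2002) Kernel independent component analysis. \emph{J. Mach. Learn. Res.}, \textbf{3}, 1--48.

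\bibitem[{Bergstr\"om(1944)}]{Bergstrom}
Bergstr\"om, H. (1944) On the central limit theorem. \emph{Skand. Aktuarietidskr.}, \textbf{27}, 139--153.

\bibitem[{Bianchi and Egnell(1991)}]{BE}
Bianchi, G. and Egnell, H. (1991) A note on the Sobolev inequality. \emph{J. Funct. Anal.}, \textbf{100}, 18--24.

\bibitem[{Bruna et al.(2021)}]{BRST}
Bruna, J., Regev, O., Song, M. J. and Tang, Y. (2021) Continuous LWE. In \emph{Proc. 53rd ACM Symposium on Theory of Computing}. arXiv:2005.09595.

\bibitem[{Chen and Bickel(2005)}]{CB05}
Chen, A. and Bickel, P. J. (2005) Consistent independent component analysis and prewhitening. \emph{IEEE Trans. Signal Process.}, \textbf{53}, 3625--3632.

\bibitem[{Chen and Bickel(2006)}]{CB06}
Chen, A. and Bickel, P. J. (2006) Efficient independent component analysis. \emph{Ann. Statist.}, \textbf{34}, 2825--2855.

\bibitem[{Comon(1994)}]{Comon}
Comon, P. (1994) Independent component analysis, a new concept? \emph{Signal Process.}, \textbf{36}, 287--314.

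\bibitem[{Darmois(1953)}]{Darmois}
Darmois, G. (1953) Analyse g\'en\'erale des liaisons stochastiques. \emph{Rev. Inst. Internat. Statist.}, \textbf{21}, 2--8.

\bibitem[{Davidson and Szarek(2001)}]{DS}
Davidson, K. R. and Szarek, S. J. (2001) Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces, Vol.~I}, 317--366. Amsterdam: North-Holland.

\bibitem[{Donoho and Liu(1988)}]{DL}
Donoho, D. L. and Liu, R. C. (1988) The ``automatic'' robustness of minimum distance functionals. \emph{Ann. Statist.}, \textbf{16}, 552--586.

\bibitem[{Eriksson and Koivunen(2004)}]{EK}
Eriksson, J. and Koivunen, V. (2004) Identifiability, separability and uniqueness of linear ICA models. \emph{IEEE Signal Process. Lett.}, \textbf{11}, 601--604.

\bibitem[{Fernique(1970)}]{Fernique}
Fernique, X. (1970) Int\'egrabilit\'e des vecteurs gaussiens. \emph{C. R. Acad. Sci. Paris S\'er. A}, \textbf{270}, 1698--1699.

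\bibitem[{Gabovich(1981)}]{Gabovich}
Gabovich, Yu. R. (1981) Stability of the characterization of the multivariate normal distribution in the Skitovich--Darmois theorem. \emph{J. Soviet Math.}, \textbf{16}, 1341--1349.

\bibitem[{Goyal, Vempala and Xiao(2014)}]{GVX}
Goyal, N., Vempala, S. and Xiao, Y. (2014) Fourier PCA and robust tensor decomposition. In \emph{Proc. 46th ACM Symposium on Theory of Computing}.

\bibitem[{Gupte, Vafa and Vaikuntanathan(2022)}]{GVV}
Gupte, A., Vafa, N. and Vaikuntanathan, V. (2022) Continuous LWE is as hard as LWE \& applications to learning Gaussian mixtures. arXiv:2204.02550.

\bibitem[{Jia, Kothari and Vempala(2023)}]{JKV}
Jia, H., Kothari, P. K. and Vempala, S. S. (2023) Beyond moments: robustly learning affine transformations with asymptotically optimal error. arXiv:2302.12289.

\bibitem[{Kothari and Steurer(2017)}]{KS}
Kothari, P. K. and Steurer, D. (2017) Outlier-robust moment-estimation via sum-of-squares. arXiv:1711.11581.

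\bibitem[{Kubal, Campbell and Robeva(2024)}]{KCR}
Kubal, S., Campbell, C. and Robeva, E. (2024) Log-concave density estimation with independent components. arXiv:2401.01500.

\bibitem[{Ledoux(2001)}]{Ledoux}
Ledoux, M. (2001) \emph{The Concentration of Measure Phenomenon}. Providence: American Mathematical Society.

\bibitem[{Lukacs(1977)}]{Lukacs}
Lukacs, E. (1977) Stability theorems. \emph{Adv. Appl. Probab.}, \textbf{9}, 336--361.

\bibitem[{Mahvari and Kramer(2022)}]{MK}
Mahvari, M. M. and Kramer, G. (2022) Stability of Bernstein's theorem and soft doubling for vector Gaussian channels. arXiv:2212.04484.

\bibitem[{Matteson and Tsay(2017)}]{MT}
Matteson, D. S. and Tsay, R. S. (2017) Independent component analysis via distance covariance. \emph{J. Amer. Statist. Assoc.}, \textbf{112}, 623--637.

\bibitem[{Micciancio(2018)}]{Micciancio}
Micciancio, D. (2018) On the hardness of learning with errors with binary secrets. \emph{Theory Comput.}, \textbf{14}(13), 1--17.

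\bibitem[{Peikert(2010)}]{Peikert}
Peikert, C. (2010) An efficient and parallel Gaussian sampler for lattices. In \emph{Advances in Cryptology, CRYPTO 2010}, 80--97.

\bibitem[{Regev(2009)}]{Regev}
Regev, O. (2009) On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM}, \textbf{56}(6), Article 34.

\bibitem[{Rogozin(1961)}]{Rogozin}
Rogozin, B. A. (1961) On the increase of dispersion of sums of independent random variables. \emph{Theory Probab. Appl.}, \textbf{6}, 97--99.

\bibitem[{Samarov and Tsybakov(2004)}]{ST}
Samarov, A. and Tsybakov, A. (2004) Nonparametric independent component analysis. \emph{Bernoulli}, \textbf{10}, 565--582.

\bibitem[{Samworth and Yuan(2012)}]{SY}
Samworth, R. J. and Yuan, M. (2012) Independent component analysis via nonparametric maximum likelihood estimation. \emph{Ann. Statist.}, \textbf{40}, 2973--3002.

\bibitem[{Skitovich(1953)}]{Skitovich}
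Skitovich, V. P. (1953) On a property of the normal distribution. \emph{Dokl. Akad. Nauk SSSR}, \textbf{89}, 217--219.

\bibitem[{Sokol, Maathuis and Falkeborg(2014)}]{SMF}
Sokol, A., Maathuis, M. H. and Falkeborg, B. (2014) Quantifying identifiability in independent component analysis. \emph{Electron. J. Statist.}, \textbf{8}, 1438--1459.

\bibitem[{Vershynin(2018)}]{Vershynin}
Vershynin, R. (2018) \emph{High-Dimensional Probability}. Cambridge: Cambridge University Press.

\end{thebibliography}
\end{document}
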